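# Finite-energy breathers of the three-dimensional Kerr–Maxwell equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct real, time-periodic solutions of Maxwell's equations with the instantaneous Kerr law that decay exponentially in all three space directions. The Kerr coefficient is axisymmetric, compactly supported, and of either sign. The permittivity is scalar and can be smooth and uniformly close to 1. No tuning is needed: almost every randomly layered spherical medium works, and the breather frequencies have positive measure in every interval.

## 1. Introduction

Maxwell's equations in a nonmagnetic Kerr medium are

$$
\partial_tD=\operatorname{curl}B,\quad \partial_tB=-\operatorname{curl}E,\quad \operatorname{div}D=\operatorname{div}B=0,\quad D=\varepsilon(x)E+\chi(x)|E|^2E. \tag{1}
$$

A *breather* is a real, nonstationary, time-periodic and spatially localized solution. Finding breathers of this quasilinear system on $\mathbb R^3$ is the problem posed in [17], and it motivates the model studied in [16]. There are two obstacles. The nonlinearity generates infinitely many harmonics, none of which may radiate. It also has the same differential order as the linear part.

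### Previous results

- For the instantaneous law with bounded coefficients, the best result is due to Ohrem and Reichel [14]. They construct weak travelling breathers in slab and cylindrical waveguides, with a defocusing nonlinearity confined to the core and a period matched to the material. These solutions are periodic along the guide, so their total energy is infinite. Earlier results required Dirac masses as coefficients [5, 11].
- For retarded cubic laws, Ohrem and Reichel [15] treat slab and cylindrical guides. Ohrem [13] treats slabs designed to have a spectral gap at every relevant harmonic. These solutions also have infinite energy.
- Dohnal, Hanisch and He [8] construct polychromatic waves that are localized in one direction and decay in time.
- Localization in three directions is known for modified equations. These include time-harmonic models, in which higher harmonics are discarded or averaged out (see [2]), and a semilinear curl-curl wave equation solved by gradient fields [16].

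To my knowledge, no finite-energy breather of (1) was known in the hyperbolic regime, where $\partial D/\partial E$ is positive definite.

### New results

Fix an integer $a\ge1$. We consider the media

$$
\varepsilon(x)=1+\sum_{n\ge a}\xi_n\,b_n(|x|-n). \tag{2}
$$

The $\xi_n$ are independent and identically distributed, with a bounded density supported in a compact interval $\Xi\subset(-1,\infty)$. The $b_n:\mathbb R\to[0,1]$ are fixed measurable functions that vanish outside $[0,1)$ and equal 1 on $[\frac1{4n},1-\frac1{4n}]$. The choice $b_n=1_{[0,1)}$ gives homogeneous concentric shells. Choosing $b_n\in C_c^\infty(0,1)$ gives a smooth medium whose interfaces sharpen as $n$ grows.

Write $\mathbb B_r=\{|x|<r\}$. A function is *axisymmetric* if it depends only on $x_1^2+x_2^2$ and $x_3$. Let $R_\alpha$ be the rotation by $\alpha$ about the $x_3$-axis, and put

$$
(U_\alpha u)(x)=R_\alpha u(R_{-\alpha}x),\qquad Ju=\partial_\alpha U_\alpha u|_{\alpha=0}=e_3\times u-((e_3\times x)\cdot\nabla)u .
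$$

A *mode* of frequency $\lambda>0$ and order $m_0\ge1$ is a real field $\phi\in H(\operatorname{curl})$ with

$$
\operatorname{curl}\operatorname{curl}\phi=\lambda^2\varepsilon\phi,\qquad J^2\phi=-m_0^2\phi,\qquad \int\varepsilon|\phi|^2=1 .
$$

**Theorem 1.** *Almost every medium (2) has the following properties.*

**(A)** *For each $m_0\ge1$, the frequencies of the modes of order $m_0$ are dense in $(0,\infty)$.*

**(B)** *Let $0<\rho\le a$, let $\chi\in C_c^\infty(\mathbb B_\rho)$ be real and axisymmetric, and let $\phi$ be any mode such that*

$$
\omega_0:=\frac{\lambda}{m_0}<\frac1\rho,\qquad \kappa:=\int\chi|\phi|^4\ne0 .
$$

*There is a measurable set $\mathcal F\subset\{\omega>0:\kappa(\omega_0-\omega)>0\}$, of one-sided Lebesgue density one at $\omega_0$, such that for each $\omega\in\mathcal F$ system (1) has a solution*

$$
E(t)=U_{\omega t}u,\qquad B(t)=U_{\omega t}h \tag{3}
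$$

*with these properties:*

1. *$E,B\in C^\infty(\mathbb R;H(\operatorname{curl}))$, and $E,B$ are smooth in $(x,t)$ wherever $\varepsilon$ is smooth.*
2. *Put $s=\big((\omega_0^2-\omega^2)/(\kappa\omega^2)\big)^{1/2}$. As $\omega\to\omega_0$ in $\mathcal F$, we have $u/s\to\phi$ in $L^2(\mathbb R^3)$ and in $C^1$ near $\operatorname{supp}\chi$. The energy satisfies*
$$\int\tfrac12\varepsilon|E|^2+\tfrac34\chi|E|^4+\tfrac12|B|^2=s^2(1+o(1)).$$
3. *$|E(x,t)|+|B(x,t)|\le C_\omega e^{-\beta|x|}$ for some $\beta>0$.*
4. *The minimal period is $2\pi/(m_0\omega)$, and infinitely many temporal harmonics of $E$ are nonzero.*

**(C)** *In (B), a dense set of frequencies must be omitted. There are $\eta>0$ and a dense set of $\omega\in(\omega_0-\eta,\omega_0+\eta)$ for which no solution (3) with $u,h\in L^2$ satisfies $|u/s-\phi|\le\eta$ on $\operatorname{supp}\chi$ for any $s>0$.*

The exceptional set of media does not depend on $\chi$ or $\phi$. By (B2), the solutions lie in the hyperbolic regime for $\omega$ near $\omega_0$.

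**Corollary 2.** *Let $\chi\in C_c^\infty(\mathbb R^3)$ be axisymmetric, nonzero and of one sign, and let $\eta>0$. There is a smooth radial $\varepsilon$ with $1\le\varepsilon\le1+\eta$ such that every open interval in $(0,\infty)$ contains a positive-measure set of minimal periods of smooth, exponentially localized breathers of (1).*

These breathers are small and do not travel. We make no claim about their stability or about noncompactly supported $\chi$. The layering is needed to sustain their tails. If $\varepsilon$ is constant and $\chi=0$ outside a ball, Rellich's theorem forces every oscillating harmonic of a finite-energy periodic solution to vanish there.

### Method and credit

For rotating fields (3), the system is elliptic where the rotation is slower than light. We place the nonlinearity in that region, so no derivatives are lost there. Outside, Anderson localization traps every harmonic. This produces a dense set of resonances, but their couplings to the elliptic region are summable. A weak-type inequality then controls all the small divisors without a Diophantine condition on $\omega_0$.

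Confining the nonlinearity to an elliptic region is an idea used for waveguides in [14]. Rotating waves for semilinear equations in a ball are studied in [12]. Periodic solutions built on Anderson localization go back to [1] for lattice equations. The linear analysis adapts Carmona's formula [6], spectral averaging and the Simon–Wolff sum [18], and the negative-moment argument of [7]. We need these tools with bounds uniform in frequency and angular momentum, and prove those bounds below.

## 2. A deterministic bifurcation theorem

In this section $\varepsilon$ is any measurable axisymmetric function bounded above and below by positive constants. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to real vector fields in $L^2(\varepsilon\,dx)$. Let $A=\varepsilon^{-1}\operatorname{curl}\operatorname{curl}$ be the nonnegative self-adjoint operator with form domain $H(\operatorname{curl})$.

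Fix $m_0\ge1$, put $\Sigma=\operatorname{diag}(1,-1,1)$, and define

$$
X=\{u\in L^2:\ U_{\pi/m_0}u=-u,\ \ \Sigma u(\Sigma x)=u(x)\}.
$$

Fourier expansion in $\alpha$ gives $X=\bigoplus X_m$ over $m=m_0,3m_0,5m_0,\dots$, with $J^2=-m^2$ on $X_m$. Each $X_m$ reduces $A$. Set

$$
\Omega=\bigoplus_m m^{-1}A^{1/2}|_{X_m},\qquad G(\omega)=\omega^2(\Omega^2-\omega^2)^{-1}.
$$

The possibly unbounded operator $G(\omega)$ is defined whenever $\omega>0$ is not an eigenvalue of $\Omega$.

**Lemma 3.** *Let $\omega>0$, $f\in X$ and $u\in D(\Omega^2)$ satisfy $(\Omega^2-\omega^2)u=\omega^2f$. Put $h=\omega^{-1}\sum_m m^{-2}J\operatorname{curl}u_m$. Then $\|h\|_{L^2(dx)}=\|\Omega u\|/\omega$, and in the sense of distributions*

$$
\omega Jh=-\operatorname{curl}u,\qquad \omega J\varepsilon(u+f)=\operatorname{curl}h,\qquad \operatorname{div}h=\operatorname{div}\varepsilon(u+f)=0. \tag{4}
$$

*Wherever $\varepsilon$ is smooth,*

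$$
-\Delta u+\omega^2\varepsilon J^2u-\nabla(u\cdot\nabla\log\varepsilon)=\nabla\big(\varepsilon^{-1}\operatorname{div}\varepsilon f\big)-\omega^2\varepsilon J^2f. \tag{5}
$$

*Proof.* The components satisfy $\operatorname{curl}\operatorname{curl}u_m=m^2\omega^2\varepsilon(u_m+f_m)$. The operator $J$ commutes with curl, and $m^{-1}J=U_{\pi/(2m)}$ on fields with $J^2=-m^2$. This gives the norm identity and (4). For (5), sum over $m$, write $\operatorname{curl}\operatorname{curl}=-\Delta+\nabla\operatorname{div}$, and use the last identity in (4). ∎

Put $\mathcal N(u)=\varepsilon^{-1}\chi|u|^2u$. By (4), a solution of $u=G(\omega)\mathcal N(u)$ gives a solution (3) of (1). The left side of (5) has the scalar principal symbol

$$|\eta|^2-\omega^2\varepsilon\,((e_3\times x)\cdot\eta)^2,$$

so it is strongly elliptic where $\omega^2\varepsilon(x_1^2+x_2^2)<1$.

**Theorem 4.** *Let $O$ be a bounded axisymmetric open set on which $\varepsilon$ is smooth, and let $\chi\in C_c^\infty(O)$ be axisymmetric. Let $I\Subset(0,\infty)$ be an open interval containing $\omega_0$. Assume:*

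- **(H1)** *$\omega_0^2\sup_O\varepsilon(x)(x_1^2+x_2^2)<1$.*
- **(H2)** *The spectral subspace of $\Omega$ for $I$ has an orthonormal basis of eigenvectors $\phi=\phi_0,\phi_1,\dots$, with eigenvalues $\omega_0,\omega_1,\dots$, and the numbers $d_n=\|1_O\phi_n\|$ are summable.*
- **(H3)** *$\omega_n\ne\omega_0$ for $n\ge1$, and $\kappa=\int\chi|\phi|^4\ne0$.*

*Then there are a set $\mathcal F$ as in Theorem 1 and solutions (3), with $u=G(\omega)\mathcal N(u)$, that satisfy (B1) and (B2). Moreover, for $\omega\in\mathcal F$,*

$$
\|(1+\Omega)G(\omega)f\|\le C_\omega\|f\|\quad\text{for all }f\in X\text{ vanishing outside }O. \tag{6}
$$

*Proof.* **Step 1: small divisors.** Let

$$
S_N(\omega)=\Big(\sum_{n>N}\frac{d_n^2}{(\omega_n-\omega)^2}\Big)^{1/2},\qquad S=S_0 .
$$

For $t>0$, the intervals $|\omega-\omega_n|<d_n/t$ with $n>N$ have total length $2t^{-1}\sum_{n>N}d_n$. The integral of $S_N^2$ over their complement is at most $2t\sum_{n>N}d_n$. Chebyshev's inequality gives

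$$
|\{S_N>t\}|\le4t^{-1}\sum_{n>N}d_n .
$$

Fix $\eta>0$ and $N$. By (H3), the first $N$ terms of $S^2$ are bounded near $\omega_0$. Taking $t=\eta/(2r)$, we find for small $r$ that

$$
\big|\{\omega:|\omega-\omega_0|<r,\ |\omega-\omega_0|S(\omega)>\eta\}\big|\le8r\eta^{-1}\sum_{n>N}d_n .
$$

Since $N$ is arbitrary, each set $Z_i=\{|\omega-\omega_0|S>1/i\}$ has density zero at $\omega_0$.

Choose $r_i\downarrow0$ so that $Z_i$ has relative measure at most $2^{-i}$ in $(\omega_0-r,\omega_0+r)$ for all $r\le r_i$. From $(\omega_0-r_1,\omega_0+r_1)$ remove the points $\omega_n$ and the sets $Z_i\cap\{r_{i+1}\le|\omega-\omega_0|<r_i\}$. Let $\mathcal F$ be what remains on the side $\kappa(\omega_0-\omega)>0$. It has one-sided density one, and

$$
s^2(1+S(\omega))\to0\qquad(\omega\to\omega_0,\ \omega\in\mathcal F). \tag{7}
$$

We shall freely intersect $\mathcal F$ with smaller neighbourhoods of $\omega_0$.

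**Step 2: a resolvent bound without loss of derivatives.** Let $f\in X$ vanish outside $O$, and put $f^\perp=f-\langle f,\phi\rangle\phi$. We have $|\langle f,\phi_n\rangle|\le d_n\|f\|$. The function $(1+t)/(t^2-\omega^2)$ is bounded on $[0,\infty)\setminus I$, uniformly for $\omega$ near $\omega_0$. The spectral theorem therefore gives

$$
\|(1+\Omega)G(\omega)f^\perp\|\le C(1+S(\omega))\|f\|. \tag{8}
$$

This proves (6).

Choose an axisymmetric $\zeta\in C_c^\infty(O)$ equal to 1 near $\operatorname{supp}\chi$. Let $\mathcal H=X\cap H^3(\mathbb R^3)$, and let $\mathcal H_0$ be its subspace of fields supported in $\operatorname{supp}\chi$. By (H1), system (5) is elliptic in $O$, uniformly for $\omega$ near $\omega_0$. In particular $\phi$ is smooth in $O$. Interior elliptic regularity for (5) with source $f^\perp$, combined with (8), gives

$$
\|\zeta G(\omega)f^\perp\|_{H^3}\le C(1+S(\omega))\|f\|_{H^3},\qquad f\in\mathcal H_0 .
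$$

By (7), the operators $\mathcal K_\omega f=s^2\zeta G(\omega)f^\perp$ tend to zero in $\mathcal L(\mathcal H_0,\mathcal H)$.

**Step 3: the nonlinear equation.** Since $H^3$ is an algebra, $\mathcal N:\mathcal H\to\mathcal H_0$ is smooth. Consider

$$
w=\kappa^{-1}\langle\mathcal N(w),\phi\rangle\,\zeta\phi+\mathcal K\mathcal N(w), \tag{9}
$$

with parameter $\mathcal K\in\mathcal L(\mathcal H_0,\mathcal H)$. For $\mathcal K=0$ it has the solution $w=\zeta\phi$. The linearization there is $z\mapsto z-l(z)\zeta\phi$, where the functional $l$ satisfies $l(\zeta\phi)=3$ by homogeneity. This rank-one perturbation of the identity is invertible because $l(\zeta\phi)\ne1$.

The implicit function theorem gives solutions $w$ of (9) for $\mathcal K=\mathcal K_\omega$, with $w\to\zeta\phi$ in $\mathcal H$. Define

$$
u=s^3G(\omega)\mathcal N(w)=s\Big(\kappa^{-1}\langle\mathcal N(w),\phi\rangle\phi+s^2G(\omega)\mathcal N(w)^\perp\Big).
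$$

Then $\zeta u=sw$, so $u=G(\omega)\mathcal N(u)$. By (7) and (8), $\|(1+\Omega)(u/s-\phi)\|\to0$. Together with Lemma 3 and the embedding $H^3\subset C^{1,1/2}$, this proves (B2).

**Step 4: regularity.** Near $\operatorname{supp}\chi$, the field $u$ is small and belongs to $H^3\subset C^{1,1/2}$. There, (5) with $f=\mathcal N(u)$ is a strongly elliptic system

$$a^{ij}(x,u)\partial_i\partial_ju=F(x,u,\nabla u)$$

with smooth $a^{ij}$ and $F$. Interior Schauder regularity shows that $u$ is smooth there. Hence $f\in C_c^\infty(O)$.

Applying (6) to $J^{2i}f$ shows that $J^iu,J^ih\in L^2$ for all $i$. By (4), these fields lie in $H(\operatorname{curl})$. On an open set where $\varepsilon$ is smooth, suppose they all lie in $H^k_{\rm loc}$. Then (4) puts their curls and divergences in $H^k_{\rm loc}$, so they all lie in $H^{k+1}_{\rm loc}$. Induction proves (B1). ∎

## 3. The radial equations

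From now on $\varepsilon$ is given by (2). We write $r=|x|$ and $\hat x=x/r$.

### Separation of variables

We use the standard expansion in vector spherical harmonics [10]. Let $Y$ be a normalized real spherical harmonic of degree $\ell\ge1$ and order $m\le\ell$. Put

$$\Lambda=\ell(\ell+1),\qquad V=\Lambda^{-1/2}\nabla_{S^2}Y,\qquad W=\hat x\times V.$$

The addition theorem gives $|Y|,|V|,|W|\le C\ell^{1/2}$. For radial functions $f_i$,

$$
\operatorname{curl}\frac{f_1Y\hat x+f_2V+f_3W}{r}=\frac1r\Big(-\frac{\sqrt\Lambda}{r}f_3Y\hat x-f_3'V+\Big(f_2'-\frac{\sqrt\Lambda}{r}f_1\Big)W\Big).
$$

Thus the TE fields $f_3W/r$ and the TM fields $(f_1Y\hat x+f_2V)/r$ form reducing subspaces of $A$. A *channel* $j$ is a choice of type (TE or TM) and degree $\ell$. Its radial operator on $L^2((0,\infty),\mathsf w\,dr)$ is

$$
A_jp=\mathsf w^{-1}\big(-(\mathsf Pp')'+\mathsf P\Lambda r^{-2}p\big),\qquad 
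(\mathsf P,\mathsf w)=\begin{cases}(1,\varepsilon)&\text{TE},\\ (1/\varepsilon,1)&\text{TM}.\end{cases}
$$

Both endpoints are limit point. Indeed, $A_jp=0$ has the solution $r^{-\ell}$ near 0, and the solution starting as $r^{\ell+1}$ increases for all $r$.

On a TE subspace, $A$ acts as $A_j$. On a TM subspace, the polar decomposition of curl identifies $A$, off its kernel, with $\operatorname{curl}\varepsilon^{-1}\operatorname{curl}$ acting on the fields $pW/r$. This is again $A_j$.

The reflection condition in $X$ selects $Y\propto\sin m\varphi$ for TE and $Y\propto\cos m\varphi$ for TM, where $\varphi$ is the azimuth. Consequently $X=\bigoplus X_{j,m}$, with one summand for each channel and each admissible $m\le\ell$. On that summand, off its kernel, $\Omega$ is unitarily equivalent to $m^{-1}A_j^{1/2}$.

For $k>0$, put $q=\mathsf Pp'/k$ and $y=(p,q)$. The equation $A_jp=k^2p$ becomes

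$$
p'=\frac{k}{\mathsf P}\,q,\qquad q'=-\Big(k\mathsf w-\frac{\mathsf P\Lambda}{kr^2}\Big)p . \tag{10}
$$

The associated electric field $\mathcal E$ and the field $k^{-1}\operatorname{curl}\mathcal E$ are

$$
\frac prW\qquad\text{and}\qquad-\frac1r\Big(\frac{\mathsf P\sqrt\Lambda}{kr}\,pY\hat x+qV\Big), \tag{11}
$$

in this order for TE and in the opposite order for TM. Hence $e(r):=\int_{|x|=r}|\mathcal E|^2$ equals $p^2$ for TE and $q^2+\Lambda p^2/(k\varepsilon r)^2$ for TM.

Write $y=|y|(\sin\theta,\cos\theta)$. Let a dot denote $\partial/\partial\xi_n$, with $y(n)$ fixed. Equation (10) gives $(\dot pq-p\dot q)'=kb_n(r-n)e(r)$. Therefore

$$
\frac{\partial\theta(R)}{\partial\xi_n}=\frac{k}{|y(R)|^2}\int_n^{n+1}b_n(r-n)e(r)\,dr,\qquad R\ge n+1. \tag{12}
$$

### The spectral measure

The *regular solution* $y(r,k)$ is defined by $p(r,k)=\psi_\ell(kr)$ for $r\le a$. Here $\psi_\ell(z)=zj_\ell(z)$ is the Riccati–Bessel function.

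By Sturm–Liouville theory [9], there is a locally finite measure $\mu_j$ on $(0,\infty)$ such that $g\mapsto\int g\,p(\cdot,k)\,\mathsf w\,dr$ is unitary onto $L^2(\mu_j)$ and turns $A_j$ into multiplication by $k^2$. We call $k$ an *eigenfrequency* if $p(\cdot,k)\in L^2$. In that case $k^2$ is a simple eigenvalue and $\mu_j(\{k\})=\|p(\cdot,k)\|_{\mathsf w}^{-2}$.

Fix $k_*>0$. Let $\vartheta(r,k)$ be the continuous angle of $(k_*p,kq)$, defined in the same way as $\theta$, with $\vartheta(0+,k)=0$. Differentiation gives

$$
\partial_r\vartheta=\frac{k_*}{\mathsf P}\cos^2\vartheta+\frac{k^2\mathsf w-\mathsf P\Lambda r^{-2}}{k_*}\sin^2\vartheta,\qquad
\partial_k\vartheta=\frac{2kk_*\int_0^r\mathsf wp^2}{k_*^2p^2+k^2q^2}.
$$

For $k_*/2\le k\le2k_*$ it follows that

$$
0\le\vartheta(R,k)\le Ck_*R,\qquad 1\le\frac{|y(R,k)|^2\,\partial_k\vartheta(R,k)}{\int_0^R\mathsf wp^2}\le4, \tag{13}
$$

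with $C$ independent of the channel.

The problem on $(0,R)$ with boundary condition $\vartheta(R)\equiv\alpha\pmod\pi$ has a spectral measure with mass $(\int_0^R\mathsf wp^2)^{-1}$ at each of its eigenfrequencies. Since infinity is limit point, these measures converge vaguely to $\mu_j$ as $R\to\infty$, for each $\alpha$. Average over $\alpha\in[0,\pi)$, change variables from $\alpha$ to $k$, and use (13) and Fatou's lemma. This gives a form of Carmona's formula:

$$
\int g\,d\mu_j\le\frac4\pi\liminf_{R\to\infty,\ R\in\mathbb N}\int\frac{g(k)}{|y(R,k)|^2}\,dk,\qquad 0\le g\in C_c(k_*/2,2k_*). \tag{14}
$$

### Tunnelling

**Lemma 5.** *Let $\rho\le a$ and $\omega_+\rho<1$. Let $Z$ be a compact subset of an interval $(r_1,r_2)\subset(0,\rho)$. There are $C,c>0$ such that, for all $\ell$ and $0<k\le\omega_+\ell$, every solution of (10) on $(r_1,r_2)$ satisfies*

$$
\sup_Z(|p|+|p'|)\le Ce^{-c\ell}\|p\|_{L^2(r_1,r_2)} .
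$$

*Proof.* Here $p''=(\Lambda r^{-2}-k^2)p$. The coefficient is at least $c_1^2\ell^2$, where $c_1^2=\rho^{-2}-\omega_+^2$. Choose points $r_\pm$ on either side of $Z$, at distances from $Z$ bounded below, with $|p(r_\pm)|\le C\|p\|_{L^2}$. Between them, the maximum principle gives

$$|p(r)|\le C\|p\|_{L^2}\big(e^{-c_1\ell(r-r_-)}+e^{-c_1\ell(r_+-r)}\big).$$

This bounds $p$ on a neighbourhood of $Z$. The equation then bounds $p''$, and interpolation bounds $p'$. ∎

## 4. Localization with summable couplings

Fix $\delta\in(0,1)$ and put $K_\ell=(\delta,\ell/\delta)$. Constants in this section may depend on $\delta$, but not on the channel or on $k\in K_\ell$.

Let $T_n\in SL_2(\mathbb R)$ be the propagator of (10) from $n$ to $n+1$. Among the random variables it depends only on $\xi_n$. Put $T_{n',n}=T_{n'-1}\cdots T_n$, and let $\mathbb E_n$ denote expectation in $\xi_n$ alone.

Solutions depend continuously on $(k,\xi)\in(0,\infty)\times\Xi^{\mathbb N}$, so their $L^2$ norms are lower semicontinuous. Conditions of square integrability therefore define $\sigma$-compact sets, whose projections are again $\sigma$-compact. This gives the measurability needed below.

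We use **Furstenberg's theorem** in the following form [4, Part A, Chapters II–III]. Let $M_i$ be i.i.d. in $SL_2(\mathbb R)$ with a compactly supported law. Suppose the support lies in no compact subgroup and preserves no finite nonempty set of lines. Then $N^{-1}\mathbb E\log|M_N\cdots M_1v|$ converges to a positive constant, uniformly in unit vectors $v$.

**Lemma 6.** *There are an integer $C_0\ge a+2$ and constants $C,\gamma>0$, $\tau\in(0,1)$ with the following property. Put $n_\ell=C_0\ell$. For $k\in K_\ell$, $n'\ge n\ge n_\ell$ and $|v|=1$:*

1. *All propagators within $[n,n+1]$ have norm at most $C$.*
2. *$\mathbb E_n|MT_nv|^{-2}\le C$ for every fixed $M\in SL_2(\mathbb R)$.*
3. *$\mathbb E|T_{n',n}v|^{-1}+\mathbb E|T_{n',n}^{-1}v|^{-\tau}\le Ce^{-\gamma(n'-n)}$.*

*Proof.* Put $\nu=\sqrt{1+\xi_n}$. On $[n,n+1]$, compare (10) with the model system in which $b_n=1$ and $\Lambda=0$. For TE, the model propagator over a distance $r$ is $M(\nu,k\nu r)$, where

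$$
M(\nu,\alpha)=\begin{pmatrix}\cos\alpha&\nu^{-1}\sin\alpha\\-\nu\sin\alpha&\cos\alpha\end{pmatrix}.
$$

For TM it is conjugated by a fixed rotation through $\pi/2$. These matrices are uniformly bounded.

The true and model coefficient matrices differ in $L^1(n,n+1)$ by at most

$$C\Big(\frac kn+\frac{\ell^2}{kn^2}\Big)\le \frac C{C_0}.$$

By Duhamel's formula and Gronwall's inequality, the propagators differ by $O(1/C_0)$. This proves part 1.

For part 2, start from $y(n)=v$. Each component of the model solution is a sinusoid whose amplitude and frequency are bounded below. Its squared integral over $[n+\frac14,n+\frac34]$ is therefore bounded below. Also $e\le C|y|^2$ on $[n,n+1]$. For large $C_0$, formula (12) gives

$$ck\le\partial_{\xi_n}\theta(n+1)\le Ck\qquad(\xi_n\in\Xi).$$

Each value of $\theta(n+1)$ modulo $\pi$ is thus taken at most $Ck+1$ times. Since $k>\delta$, this angle has a uniformly bounded density. Part 2 now follows from part 1 and the area identity

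$$\int_0^\pi|M(\sin\theta,\cos\theta)|^{-2}d\theta=\pi.$$

For part 3, let $\pi_k$ be the law of $M(\nu,k\nu)$. Let $\pi_\infty$ be the law of $M(\nu,\alpha)$ with $\alpha$ uniform on $[0,2\pi)$ and independent of $\nu$. By the Riemann–Lebesgue lemma, $k\mapsto\pi_k$ is weakly continuous on the compact set $[\delta,\infty]$.

The support of each $\pi_k$ contains two matrices $M(\nu_i,\alpha_i)$ with $\nu_1\ne\nu_2$ and $\alpha_i/\pi$ irrational. Neither preserves a finite nonempty set of lines. Their invariant quadratic forms are the multiples of $\nu_i^2p^2+q^2$, so they lie in no common compact subgroup. Furstenberg's theorem therefore applies to every $\pi_k$.

The function

$$g_N(k)=\min_{|v|=1}\mathbb E_{\pi_k}\log|M_N\cdots M_1v|$$

is continuous in $k$ and superadditive in $N$, and it tends to infinity with $N$. Cover $[\delta,\infty]$ by finitely many open sets on each of which some $g_{N_i}$ is at least 2. A common multiple $N$ of the $N_i$ satisfies $g_N\ge2$ everywhere. The same bound holds for products of inverses, because $M(\nu,\alpha)^{-1}$ is the conjugate of $M(\nu,\alpha)$ by $\operatorname{diag}(1,-1)$.

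Now enlarge $C_0$. Every true block $\Pi=T_{n+N,n}^{\pm1}$ then satisfies $\mathbb E\log|\Pi v|\ge1$ and $|\log|\Pi v||\le C$. For small $\tau$,

$$
\mathbb E|\Pi v|^{-\tau}\le1-\tau+C\tau^2\le1-\tau/2 .
$$

Independence of the blocks gives exponential decay of $\mathbb E|T_{n',n}^{\pm1}v|^{-\tau}$. Finally, part 2 gives $\mathbb E|T_{n',n}v|^{-2}\le C$. Hölder interpolation between the exponents $\tau$ and 2 completes the proof. ∎

Fix $n\ge n_\ell$ and all $\xi_i$ with $i\ne n$. Insert $y(R)=T_{R,n+1}T_ny(n)$ into (14), and use Fatou's lemma and Lemma 6(2). A partition of unity then yields the following inequality of measures:

$$
\mathbb E_n\,\mu_j(dk)\le C|y(n,k)|^{-2}\,dk\qquad\text{on }K_\ell . \tag{15}
$$

**Proposition 7.** *Almost surely the following hold.*

1. *Every $A_j$ has a complete set of eigenfunctions, and its eigenfrequencies are dense in $(0,\infty)$.*
2. *Let $0<\rho_1<\rho\le a$ and $I=(\omega_-,\omega_+)$, with $\omega_->0$ and $\omega_+\rho<1$. Then $\sum\|1_{\mathbb B_{\rho_1}}\phi\|<\infty$. The sum runs over all channels, all $1\le m\le\ell$, and all eigenfrequencies $k\in mI$, and $\phi$ is the corresponding normalized eigenfield.*

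*Proof.* Put $Q(k)^2=\int_0^{n_\ell}\mathsf w\,p(r,k)^2dr$. Apply (13) on the dyadic intervals $[k_*,2k_*]$ covering $K_\ell$. This gives the deterministic bound

$$
\int_{K_\ell}\frac{Q^2}{|y(n_\ell)|^2}\,dk\le C\ell^2 .
$$

By Lemma 6(1), $\|p\|_{\mathsf w}\le Q+C\sum_{n\ge n_\ell}|y(n)|$. For $n\ge n_\ell$, neither $Q$ nor $y(n)$ depends on $\xi_n$. Apply (15) term by term. Then apply Lemma 6(3), conditionally on the $\xi_i$ with $i<n_\ell$. Using Cauchy–Schwarz in the last step, we obtain

$$
\begin{aligned}
\mathbb E\int_{K_\ell}Q\|p\|_{\mathsf w}\,d\mu_j
&\le C\,\mathbb E\int_{K_\ell}\Big(\frac{Q^2}{|y(n_\ell)|^2}+\sum_{n\ge n_\ell}\frac{Q}{|y(n)|}\Big)dk\\
&\le C\,\mathbb E\int_{K_\ell}\Big(\frac{Q^2}{|y(n_\ell)|^2}+\frac{Q}{|y(n_\ell)|}\Big)dk\le C\ell^2 .
\end{aligned}
$$

Almost surely, then, $\mu_j$-almost every $k\in K_\ell$ is an eigenfrequency. Letting $\delta\to0$ along a sequence proves completeness. The estimate also says that

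$$
\mathbb E\sum_{\text{eigenfrequencies }k\in K_\ell}\frac{Q(k)}{\|p(\cdot,k)\|_{\mathsf w}}\le C\ell^2 . \tag{16}
$$

For part 2, it suffices to treat rational $\rho_1,\rho,\omega_\pm$. Choose $\delta$ with $I\subset(\delta,1/\delta)$, so that $mI\subset K_\ell$. For $k\in mI$, the regular solution is positive and convex on $(0,\rho)$. Hence $p(r)/r\le p'(r)\le p'(\rho_1)$ for $r\le\rho_1$. By (11) and Lemma 5,

$$
\|1_{\mathbb B_{\rho_1}}\mathcal E\|\le C\ell\,p'(\rho_1)\le Ce^{-c\ell}Q(k).
$$

The normalized eigenfield is $\mathcal E/\|p\|_{\mathsf w}$. There are $2\ell$ pairs $(j,m)$ of degree $\ell$. By (16), the sum in part 2 has expectation at most $C\sum_\ell\ell^3e^{-c\ell}<\infty$.

It remains to prove density. Fix $\xi_*$ in the support of the law of $\xi_n$. Almost surely, for each $N$ there is an integer $r_N\ge N$ with $|\xi_n-\xi_*|\le1/N$ for $r_N\le n\le r_N+N$. Then $\int_{r_N}^{r_N+N}|\varepsilon-1-\xi_*|^2dr=o(N)$. For $k>0$ and $0\ne g\in C_c^\infty(0,1)$, put

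$$
f_N(r)=N^{-1/2}g\Big(\frac{r-r_N}{N}\Big)\sin\big(k\sqrt{1+\xi_*}\,r\big).
$$

The norms of $f_N$ are bounded below for large $N$, while $(A_j-k^2)f_N\to0$ in the dual of the form domain. Thus $k^2$ lies in the spectrum. Since the eigenfunctions are complete, the eigenfrequencies are dense. ∎

## 5. Absence of exact resonances

All channels see the same random medium, so their eigenfrequencies are not independent. The next proposition will give (H3).

**Proposition 8.** *Let $j,j'$ be channels and $\sigma>0$, with $(j',\sigma)\ne(j,1)$. Almost surely there is no eigenfrequency $k$ of $j$ for which $\sigma k$ is an eigenfrequency of $j'$.*

*Proof.* **Step 1: two shells randomize both phases.** For the regular solutions, consider

$$
\Theta(k,\xi_a,\xi_{a+1})=\big(\theta_j(a+2,k),\ \theta_{j'}(a+2,\sigma k)\big)\in(\mathbb R/\pi\mathbb Z)^2 .
$$

This map is real-analytic on $(0,\infty)\times(-1,\infty)^2$. Let $e$ and $\tilde e$ be the functions in (12) for the two solutions. The Jacobian of $\Theta$ in $(\xi_a,\xi_{a+1})$ vanishes exactly when the two ratios

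$$
\frac{\int b_n(r-n)\,\tilde e(r)\,dr}{\int b_n(r-n)\,e(r)\,dr},\qquad n=a,\ a+1, \tag{17}
$$

coincide.

At $\xi_a=\xi_{a+1}=0$ we have $e(r)=F_j(kr)$ and $\tilde e(r)=F_{j'}(\sigma kr)$, where

$$
F_{{\rm TE},\ell}(z)=\psi_\ell(z)^2,\qquad F_{{\rm TM},\ell}(z)=\psi_\ell'(z)^2+\Lambda z^{-2}\psi_\ell(z)^2 .
$$

These functions are entire, nonconstant, and bounded on the real axis.

Suppose that $F_{j'}(\sigma z)/F_j(z)$ is constant. The two types must agree, since only the TE functions have positive zeros. The orders of vanishing at 0 then force the degrees to agree. Since $F_j$ is not a monomial, comparison of Taylor coefficients gives $\sigma=1$. This case is excluded.

The quotient is therefore a nonconstant meromorphic function, so it is strictly monotone on some interval $(0,z_0)$. The ratios (17) are weighted means of it over disjoint intervals, and hence they differ for small $k$.

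Thus the analytic Jacobian is not identically zero, and its zero set is null. For almost every $k$, the random point $\Theta(k,\cdot)$ consequently has an absolutely continuous law on the torus.

**Step 2: averaging over a third shell.** Fix $\delta$ and let $n=n_\ell\ge a+2$, where $\ell$ is the degree of $j$. Write $\hat\xi=(\xi_i)_{i\ne n}$. Let $Z(\hat\xi)$ be the set of $k\in K_\ell$ for which *some* value $\xi_n\in\Xi$ makes $k$ an eigenfrequency of $j$ and $\sigma k$ an eigenfrequency of $j'$.

Fix $k$ as in Step 1, and fix all $\xi_i$ with $i\ge a+2$ and $i\ne n$. Each of the two equations has at most one direction at $r=n+1$ that gives a solution square integrable at infinity. If either direction does not exist, then $k\notin Z(\hat\xi)$.

Otherwise, propagate both directions back to $r=a+2$. As $\xi_n$ varies, they trace a smooth curve in the torus. This curve does not depend on $\xi_a,\xi_{a+1}$, and $k\in Z(\hat\xi)$ exactly when $\Theta$ lies on it. By Step 1, this has probability zero.

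By Fubini's theorem, $Z(\hat\xi)$ is Lebesgue null for almost every $\hat\xi$. It does not depend on $\xi_n$, so (15) gives $\mu_j(Z(\hat\xi))=0$ almost surely. A resonant eigenfrequency in $K_\ell$ would be an atom of $\mu_j$ in this set, so there is none. Finally let $\delta\to0$ along a sequence. ∎

## 6. Proof of Theorem 1

We first record one more almost sure estimate. If (10) has a nonzero solution $y$ that is square integrable at infinity, put $D_j(k,n)=|y(n)|/|y(n_\ell)|$. Otherwise put $D_j(k,n)=0$.

The existence of this solution, and its direction at $n$, depend only on the $\xi_i$ with $i\ge n$. They are therefore independent of $T_{n,n_\ell}$. Lemma 6(3) gives $\mathbb E\,D_j(k,n)^\tau\le Ce^{-\gamma(n-n_\ell)}$ for $k\in K_\ell$. Hence

$$
\mathbb E\int_\delta^{1/\delta}\sum_j\sum_{m=1}^{\ell}\sum_{n\ge n_\ell}\ell^{-3}e^{\gamma(n-n_\ell)/2}D_j(m\omega,n)^\tau\,d\omega<\infty .
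$$

Almost surely, for almost every $\omega\in(\delta,1/\delta)$, we thus have

$$
D_j(m\omega,n)\le C_\omega\,\ell^{3/\tau}e^{-\gamma'(n-n_\ell)},\qquad \gamma'=\frac{\gamma}{2\tau}, \tag{18}
$$

for all $j$, all $1\le m\le\ell$ and all $n\ge n_\ell$.

Fix a medium for which this holds for every rational $\delta$, Proposition 7 holds, and Proposition 8 holds for all pairs of channels and all rational $\sigma$. These conditions have probability one and involve neither $\chi$ nor $\phi$. Proposition 7(1), in any channel with $\ell\ge m_0$, proves (A).

### Existence, (B1) and (B2)

By Proposition 8 with $\sigma=1$, the frequency $\lambda$ belongs to exactly one channel. So $\phi$ is a single field of the form (11). After a rotation about the axis, which leaves (1) unchanged, we may assume $\phi\in X$.

Choose $\rho_0<\rho_1<\rho$ with $\operatorname{supp}\chi\subset\mathbb B_{\rho_0}$. Choose $I=(\omega_-,\omega_+)\ni\omega_0$ with $\omega_->0$ and $\omega_+\rho<1$, and a rational $\delta$ with $I\subset(\delta,1/\delta)$. Put $O=\mathbb B_{\rho_1}$.

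Hypothesis (H1) holds because $\varepsilon=1$ on $O$. Proposition 7 gives (H2). An eigenvector of $\Omega$ in $X_{j',m}$ with eigenvalue $\omega_0$ has frequency $(m/m_0)\lambda$. By Proposition 8 and the simplicity of the radial eigenvalues, it is a multiple of $\phi$. This gives (H3).

Theorem 4 now provides $\mathcal F\subset I$ and solutions with (B1) and (B2). We remove from $\mathcal F$ the null set on which (18) fails.

### Exponential decay (B3)

Fix $\omega\in\mathcal F$. Constants may now depend on $\omega$, but not on $(j,m)$.

Let $u_{j,m}$ be the component of $u$ in $X_{j,m}$, let $h_{j,m}$ be its magnetic field from Lemma 3, and put $k=m\omega$. The projection onto $X_{j,m}$ acts on each sphere separately. So for $r>\rho_0$, the field $u_{j,m}$ has the form (11) for some solution $y$ of (10). From (11),

$$
\|y\|_{L^2(\rho_0,\infty)}\le C\|(1+\Omega)u\|,\qquad |u_{j,m}(x)|+|h_{j,m}(x)|\le C\ell^2|y(|x|)|. \tag{19}
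$$

Let $\zeta$ be a smooth radial function that is 0 near $\overline{\mathbb B}_{\rho_0}$ and 1 near the complement of $\mathbb B_{\rho_1}$. Then $\zeta u_{j,m}=G(\omega)f$, where

$$
k^2f=\operatorname{curl}(\nabla\zeta\times u_{j,m})+\nabla\zeta\times\operatorname{curl}u_{j,m}.
$$

This source is supported in a compact shell inside $\{\rho_0<r<\rho_1\}$. There it is bounded by a fixed power of $\ell$ times $|p|+|p'|$. Lemma 5 and (19) give $\|f\|\le Ce^{-c\ell}$.

By (6) and (11), $\|y\|_{L^2(\rho_1,\infty)}\le Ce^{-c\ell}$. Since $|y'|\le C\ell^2|y|$ on this half-line, we also have $\sup_{r\ge\rho_1}|y|\le Ce^{-c\ell}$, with a smaller $c$. Combining this with (18) and Lemma 6(1), we obtain for $r\ge\rho_1$ and $0<\beta\le\gamma'$

$$
|y(r)|\le C\ell^{3/\tau}e^{-c\ell}e^{-\gamma'(r-n_\ell)_+}\le C\ell^{3/\tau}e^{-(c-\beta C_0)\ell}e^{-\beta r}.
$$

Choose $\beta<c/C_0$ and sum the pointwise bound in (19) over $(j,m)$. This proves (B3) for $r\ge\rho_1$. On $\overline{\mathbb B}_{\rho_1}$ the fields are smooth, hence bounded.

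### Period and harmonics (B4)

We have $U_{2\pi/m_0}u=u$, and $u_{m_0}\ne0$ by (B2). So the minimal period is $2\pi/(m_0\omega)$.

We claim that $\partial_\varphi|\phi|^2$ does not vanish identically in $\mathbb B_a$.

- For TE, $|\phi|^2$ is a nonzero radial factor times $|V|^2$. On the circle of latitude through a maximum point of $|Y|$, the field $V$ vanishes at that point but not identically.
- For TM, $r^2|\phi|^2$ is a nonzero multiple of $\Lambda(\lambda r)^{-2}\psi_\ell(\lambda r)^2Y^2+\psi_\ell'(\lambda r)^2|V|^2$. If this expression were independent of $\varphi$ for $r<a$, it would be so for all $r$ by analyticity. At a positive zero of $\psi_\ell'$ this would make $Y^2$ independent of $\varphi$, which is false.

Since $\phi$ is analytic in $\mathbb B_a$, there is a closed ball $Z\subset\{\chi\ne0\}$ on which $\partial_\varphi|\phi|^2\ne0$. By (B2), after shrinking $\mathcal F$, the function $t\mapsto|E(x,t)|^2$ is nonconstant for every $x\in Z$.

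Suppose $E$ had finitely many harmonics. Let $N$ be the highest one that does not vanish identically on $Z$. The equation

$$\partial_t^2(\chi|E|^2E)=-\operatorname{curl}\operatorname{curl}E-\partial_t^2E$$

shows that $|E|^2E$ is a trigonometric polynomial of degree at most $N$ on $Z$. But at a point where the $N$-th harmonic of $E$ is nonzero, its degree is $N+\deg|E|^2>N$. This contradiction proves (B4).

### Necessity of the gaps (C)

Take $\omega$ such that $k=m_0\omega$ is an eigenfrequency of the channel of $\phi$. Such $\omega$ are dense. Write $\phi=c\,\mathcal E(\cdot,\lambda)$ in terms of the regular solution, and put $\tilde\phi=c\,\mathcal E(\cdot,k)$ with the same $Y$. Then $\tilde\phi$ is an eigenfield of $A$, and $\tilde\phi=\phi+O(|\omega-\omega_0|)$ uniformly on $\mathbb B_a$.

For any solution (3) as in (C), the component of order $m_0$ lies in $D(A)$ and satisfies $(A-k^2)u_{m_0}=k^2\mathcal N(u)_{m_0}$. Pairing with $\tilde\phi$ gives

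$$
0=\int\chi|u|^2u\cdot\tilde\phi=s^3(\kappa+O(\eta)).
$$

This is impossible for small $\eta$. Theorem 1 is proved. ∎

### Proof of Corollary 2

Choose $a$ with $\operatorname{supp}\chi\subset\mathbb B_a$. Take $b_n\in C_c^\infty(0,1)$ and $\xi_n$ uniform on $[0,\eta]$, and fix a medium for which Theorem 1 holds.

Given a bounded frequency interval $(\lambda_-,\lambda_+)$, choose $m_0>a\lambda_+$. By (A), there is a mode of order $m_0$ with frequency in this interval. It is analytic and not identically zero in $\mathbb B_a$. Since $\chi$ has one sign, $\kappa\ne0$. Part (B), with $\rho=a$, gives a positive-measure set of breather frequencies $m_0\omega$ in the interval. ∎
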